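\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}

\numberwithin{equation}{section}

\begin{document}

\title{Simultaneous Thin-Shell Estimates and Equilateral Sets of Polynomial Size in Arbitrary Normed Spaces}
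\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subset of a normed space is equilateral if all of its non-zero distances are equal. We show that every $n$-dimensional normed space contains an equilateral set of cardinality at least
\[
c \, n^{\frac{1}{17}} (\log n)^{-\frac{9}{17}} ~,
\]
where $c>0$ is universal. This establishes polynomial growth of the equilateral number, and improves the bound $\exp(c\sqrt{\log n})$ of Swanepoel and Villa. The same proof embeds isometrically every metric space of this cardinality whose distances are polynomially close to one another. The main step is a thin-shell estimate which holds for all pairwise distances of a conditioned Gaussian configuration at once, and which persists when the radii of the shells are moved independently. As a consequence, every convex body in $\Real^n$ has at least $c n^{1/18}$ pairwise touching translates.
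\end{abstract}

\section{Introduction}

Let $\norm{\cdot}$ be a norm on $\Real^n$, $n \geq 2$, with unit ball $K$. A set $S \subset \Real^n$ is called equilateral if $\norm{x-y}$ takes the same value for all distinct $x,y \in S$. The largest cardinality of such a set is the equilateral number $e(K)$. We are interested in lower bounds on $e(K)$ which depend on the dimension alone. The letters $c,C,c_1$, etc. stand for positive universal constants; those without a subscript may differ between appearances.

Petty \cite{Petty} proved that $e(K) \leq 2^n$, with equality for the cube, and that $e(K) \geq 4$ when $n \geq 3$. He asked whether the Euclidean value is always a lower bound:
\begin{equation} \label{eq:Petty}
e(K) \geq n+1 \; ?
\end{equation}
It is not obvious even that $e(K)$ must tend to infinity with $n$. This was shown by Brass \cite{Brass} and Dekster \cite{Dekster}. Using Brouwer's fixed point theorem, they verified (\ref{eq:Petty}) for norms which are sufficiently close to a Euclidean one, and Dvoretzky's theorem then gives, for every norm:
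\[
e(K) \geq c (\log n)^{c} ~.
\]

Swanepoel and Villa \cite{SwanepoelVilla} found a fixed point argument for norms close to that of $\ell_\infty^n$. They combined it with the theorem of Alon and V. Milman \cite{AlonMilman}, by which every $n$-dimensional space has a subspace of dimension $\exp(c \sqrt{\log n})$ that is close either to $\ell_2$ or to $\ell_\infty$, and obtained:
\begin{equation} \label{eq:SV}
e(K) \geq \exp(c \sqrt{\log n}) ~.
\end{equation}
To our knowledge (\ref{eq:SV}) is the best general estimate, and it has remained open whether $e(K)$ must grow like a power of $n$. The order $\sqrt{\log n}$ in the Alon--Milman theorem is optimal, so that theorem cannot supply such a bound. Much more is known for special classes of norms; see \cite{Kobos,Frankl} and the survey \cite{SwanepoelSurvey}.

The approximate problem behaves very differently. Arias-de-Reyna, Ball and Villa \cite{ABV} used concentration of the distance between random points to produce, in every normed space, exponentially many points whose distances agree up to a fixed factor $1+\eps$. To turn a random construction into an exact one, it would be enough to have a family of random configurations, indexed by a list of prescribed distances, such that:
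\begin{itemize}
\item Each distance is concentrated around its prescribed value.
\item The prescribed values may be moved independently of each other, by more than the width of concentration.
\item The configurations may be sampled continuously in these values.
\end{itemize}
We construct such a family for an arbitrary norm.

\subsection{The Results}

\begin{thm} \label{thm:main}
For every norm on $\Real^n$, with unit ball $K$:
\[
e(K) \geq c \, n^{\frac{1}{17}} (\log n)^{-\frac{9}{17}} ~.
\]
\end{thm}

Theorem \ref{thm:main} is the case of equal distances in the following embedding theorem.

\begin{thm} \label{thm:embed}
Let $m \geq 3$ satisfy $m^{17} \leq c n / \log^9 n$, and let
\[
1 \leq d_{ij} \leq 1 + \frac{c}{m^8 \log^4 n} \;\;\;\;\; (1 \leq i < j \leq m)
\]
be arbitrary numbers. Then for every norm on $\Real^n$ there exist $x_1,\ldots,x_m \in \Real^n$ with $\norm{x_i - x_j} = d_{ij}$ for all $i<j$.
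\end{thm}

\begin{rem}
These results settle the question of polynomial growth. They fall short of a linear bound such as (\ref{eq:Petty}), and we have no reason to think that the exponent $1/17$ is optimal.
\end{rem}

Two convex bodies touch if they intersect but their interiors do not. For a convex body $L \subset \Real^n$, the translates $x+L$ and $y+L$ touch exactly when $x-y$ lies on the boundary of $L-L$. Taking $K = L-L$ in Theorem \ref{thm:main}, we get:

\begin{cor}
Every convex body in $\Real^n$, centrally symmetric or not, has at least $c n^{1/18}$ pairwise touching translates.
\end{cor}

\subsection{The Approach}

From now on $n$ exceeds a large universal constant. This loses nothing: for bounded $n$ and small $c$, Theorem \ref{thm:main} is trivial and Theorem \ref{thm:embed} is vacuous. Let $\EE$ denote the set of pairs $e = \set{i,j} \subset \set{1,\ldots,m}$, and put $N = nm$. For $x = (x_1,\ldots,x_m) \in (\Real^n)^m = \Real^N$ and $D \in (0,\infty]^{\EE}$, set:
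\[
d_e(x) := \norm{x_i - x_j} ~,~ \CC(D) := \set{x \in \Real^N \; ; \; d_e(x) \leq D_e \;\; \forall e \in \EE} ~.
\]
For a Euclidean structure chosen in Section \ref{sec:edge}, let $\gamma_N$ be the standard Gaussian measure. We write:
\[
V(D) := \log \gamma_N(\CC(D)) ~,
\]
and let $\mu_D$ denote $\gamma_N$ conditioned on $\CC(D)$. We will show that under $\mu_D$, every difference $x_i - x_j$ lies in a thin shell at the boundary of $D_{ij} K$.

The plan resembles the proof by Gu\'edon and E. Milman \cite{GuedonMilman} of their thin-shell estimate for the Euclidean norm, which builds on work of Klartag \cite{Klartag} and Fleury \cite{Fleury}. They study a family of marginals of a log-concave measure, and treat the radial parameter by concavity. The remaining parameters are treated by a log-Lipschitz estimate, which comes from convexity and is made effective by adding a Gaussian vector. The two are combined by splitting an entropy into a conditional and a marginal part. No theorem of \cite{GuedonMilman} is invoked here, but each of these steps has a counterpart:
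\begin{itemize}
\item $V$ is concave in each radius $D_e$, so a lower bound on its slope yields a thin shell.
\item $\gamma_N(\CC(D))$ is log-Lipschitz in $D$, so it is enough to bound the slope at the symmetric point $D = \mathbf{1} = (1,\ldots,1)$.
\item At that point, we add a small Gaussian vector and split the entropy of a configuration between its shape and its centroid.
\end{itemize}

The new difficulty is that a single constraint might be almost implied by all of the others. In that case $d_e$ would not follow $D_e$ when the latter is increased. Our main technical result, Theorem \ref{thm:edge}, excludes this. Its proof resamples the points one at a time. If single constraints were redundant, the region available to the next point would hardly move, even after every point had been replaced. The new points would then locate this region very precisely, since it follows them under translation. On the other hand they would be nearly independent samples from it, and an entropy computation shows that such samples cannot achieve this precision.

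Several ideas are taken from elsewhere:
\begin{itemize}
\item We bound entropies by cross-entropies against log-concave densities, as Cover and Zhang do in \cite{CoverZhang}. Lemma \ref{lem:continuity} is a variant of the Wasserstein continuity of entropy due to Polyanskiy and Wu \cite{PolyanskiyWu}.
\item We sample all of the measures $\mu_D$ by running Eldan's stochastic localization \cite{Eldan} along a single Brownian path. Stability of this sampler under a change of the measure was used by El Alaoui, Montanari and Sellke \cite{AMS}. A related coupling appears in the solution of the thin-shell conjecture by Klartag and Lehec \cite{KlartagLehec}.
\item The final use of Brouwer's theorem follows \cite{Brass,Dekster,SwanepoelVilla}.
\end{itemize}
We do not need the recent dimension-free thin-shell and Poincar\'e inequalities \cite{KlartagLehec,BKL}.

\medskip

Section \ref{sec:edge} contains the proof that no constraint is redundant. Section \ref{sec:shell} turns this into a thin-shell estimate, uniformly over a box of radii, and Section \ref{sec:exact} deduces Theorems \ref{thm:embed} and \ref{thm:main}. The continuous sampler is constructed in the Appendix.

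\section{A non-redundancy estimate} \label{sec:edge}

Given a Euclidean norm $\abs{\cdot}$ on $\Real^n$, let $G$ be a standard Gaussian vector and $\norm{\cdot}_*$ the norm dual to $\norm{\cdot}$. We use the $MM^*$-estimate of Figiel--Tomczak-Jaegermann and Pisier (see \cite[Chapters 2--3]{PisierBook}):

\begin{thm*}
For every norm on $\Real^n$, $n \geq 2$, there is a Euclidean structure for which $\E \norm{G} \cdot \E \norm{G}_* \leq C_0 \, n \log n$.
\end{thm*}

We fix such a structure, and rescale it so that:
\begin{equation} \label{eq:position}
T := \E \norm{G} = 5 C_0 \log^2 n ~,~~ \E \norm{G}_* \leq \frac{n}{5 \log n} ~.
\end{equation}
Since $n$ is large, $1 \leq T \leq n/2$.

Let $h$ denote differential entropy, $H(\cdot | \cdot)$ relative entropy, and $W_2$ the quadratic Wasserstein distance. The barycenters of two measures differ by at most their $W_2$-distance. A probability measure $\nu$ is called $\kappa$-uniformly log-concave if its density is $e^{-\kappa |x|^2/2}$ times a log-concave function. Three standard properties of such measures will be needed. By the Brascamp--Lieb inequality \cite{BrascampLieb}:
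\begin{equation} \label{eq:BL}
\Cov(\nu) \leq \kappa^{-1} Id ~.
\end{equation}
By Talagrand's transport inequality, in the form given in \cite{BobkovLedoux}, every probability measure $\nu'$ satisfies:
\begin{equation} \label{eq:T2}
W_2^2(\nu',\nu) \leq 2 \kappa^{-1} H(\nu' | \nu) ~.
\end{equation}
Lastly, if $\kappa = 1$ and $\nu$ has barycenter at the origin, then Harg\'e's theorem \cite{Harge} compares it with the standard Gaussian measure $\gamma$:
\begin{equation} \label{eq:Harge}
\int f d\nu \leq \int f d\gamma \;\;\; \text{for every convex $f$} ~.
\end{equation}
We also note that by a change of variables, for every Borel set $\CC \subset \Real^N$:
\begin{equation} \label{eq:dilation}
\gamma_N((1+u) \CC) \leq (1+u)^N \gamma_N(\CC) \leq e^{Nu} \gamma_N(\CC) \;\;\; \forall u \geq 0 ~.
\end{equation}

\subsection{Main Result}

In this section $3 \leq m \leq n$, $\CC = \CC(\mathbf{1})$ and $\mu = \mu_{\mathbf{1}}$. Let $\CC' \supset \CC$ be the set obtained by dropping the constraint $\norm{x_1 - x_2} \leq 1$, and define the cost of this constraint by:
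\[
g := \log \frac{\gamma_N(\CC')}{\gamma_N(\CC)} ~.
\]
By symmetry, every other pair has the same cost.

\begin{thm} \label{thm:edge}
There is a universal constant $c_1 \in (0,1)$ such that:
\[
g \geq g_0 := \frac{c_1 n}{m^7 \log^4 n} ~.
\]
\end{thm}

For a finite tuple $A$ of points in $\Real^n$, set $Q(A) := \bigcap_{a \in A} (a + K)$. When $\gamma_n(Q(A)) > 0$, let $\nu_A$ denote $\gamma_n$ conditioned on $Q(A)$, and let $b(A)$ denote its barycenter. Let $X = (X_1,\ldots,X_m)$ have law $\mu$. The vectors $X_i$ are exchangeable, and the conditional law of $X_1$ given $(X_2,\ldots,X_m)$ is $\nu_{(X_2,\ldots,X_m)}$. The measures $\nu_A$ and $\mu$ are $1$-uniformly log-concave, and $\mu$ is even. Set:
\[
q := h(X_1 | X_2,\ldots,X_m) ~.
\]
This is finite, since $X$ and its marginals have log-concave densities.

We begin with three estimates for a single point of the configuration.

\begin{lem} \label{lem:one-step}
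$\E \, W_2^2(\nu_{(X_2,\ldots,X_m)} , \nu_{(X_3,\ldots,X_m)}) \leq 2g$.
\end{lem}
\begin{proof}
The first measure is the second one conditioned on a subset. Its relative entropy is therefore $\log r$, where:
\[
r := \frac{\gamma_n(Q(X_3,\ldots,X_m))}{\gamma_n(Q(X_2,\ldots,X_m))} ~.
\]
Let $\Omega$ be the set of tuples $(x_2,\ldots,x_m)$ whose pairwise distances are at most $1$. With respect to Gaussian measure, $(X_2,\ldots,X_m)$ has density $1_\Omega \, \gamma_n(Q(x_2,\ldots,x_m)) / \gamma_N(\CC)$. Hence:
\[
\E r \leq \frac{1}{\gamma_N(\CC)} \int_{\Omega} \gamma_n(Q(x_3,\ldots,x_m)) \, d\gamma_{N-n} = \frac{\gamma_N(\CC')}{\gamma_N(\CC)} = e^g ~.
\]
Jensen's inequality gives $\E \log r \leq g$, and (\ref{eq:T2}) finishes the proof.
\end{proof}

\begin{lem} \label{lem:cov}
$\E \, \tr \, \Cov(\nu_{(X_2,\ldots,X_m)}) \leq n / (3 \log n)$.
\end{lem}
\begin{proof}
The left-hand side is the least mean square error in predicting $X_1$ from $X_2,\ldots,X_m$, so it is at most $\E |X_1 - X_2|^2$. Since $\norm{X_1 - X_2} \leq 1$, we have $|X_1 - X_2|^2 \leq \norm{X_1 - X_2}_*$. By (\ref{eq:Harge}) and (\ref{eq:position}):
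\[
\E \norm{X_1 - X_2}_* \leq \sqrt{2} \, \E \norm{G}_* \leq \frac{n}{3 \log n} ~. \qedhere
\]
\end{proof}

\begin{lem} \label{lem:add-G}
Let $\sigma := 1/(m^2 T)$, and let $G$ be independent of $X$. Then:
\[
\Delta := h(X_1 + \sigma G | X_2,\ldots,X_m) - q \leq \frac{4n}{m} ~.
\]
\end{lem}
\begin{proof}
Put $\tilde{X} = (X_1 + \sigma G,X_2,\ldots,X_m)$, so that $\Delta = h(\tilde{X}) - h(X)$. Let $\rho = \max_e d_e$ be the gauge of $\CC$. By (\ref{eq:dilation}):
\[
\int e^{-2N(\rho-1)_+} d\gamma_N = \int_0^\infty 2N e^{-2Nu} \gamma_N((1+u)\CC) \, du \leq 2 \gamma_N(\CC) ~.
\]
The entropy of $\tilde{X}$ is at most its cross-entropy against the probability measure proportional to $e^{-2N(\rho-1)_+} \gamma_N$. Thus:
\[
h(\tilde{X}) \leq \log (2 \gamma_N(\CC)) + \frac{N}{2} \log (2\pi) + \frac{1}{2} \E |\tilde{X}|^2 + 2N \, \E (\rho(\tilde{X}) - 1)_+ ~,
\]
whereas $h(X) = \log \gamma_N(\CC) + \frac{N}{2} \log(2\pi) + \frac{1}{2} \E|X|^2$. We have $\E|\tilde{X}|^2 = \E|X|^2 + \sigma^2 n$, and $\rho(\tilde{X}) \leq 1 + \sigma \norm{G}$ by the triangle inequality. It follows that:
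\[
\Delta \leq \log 2 + \frac{\sigma^2 n}{2} + 2 N \sigma T \leq \frac{n}{m} + \frac{n}{m} + \frac{2n}{m} ~. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:edge}}

Set $k = m-1$, $R = 2k\sqrt{2g}$ and $\eps = e^{-22}$, and keep $\sigma$ as in Lemma \ref{lem:add-G}. We will derive a contradiction from the assumption:
\begin{equation} \label{eq:assume}
R \leq \eps \sigma \sqrt{n/k} ~.
\end{equation}
This suffices, since the failure of (\ref{eq:assume}) means that $g > \eps^2 \sigma^2 n / (8 k^3) \geq \eps^2 n / (8 m^7 T^2)$.

\subsubsection{Resampling the points}

Let $(Y_{1-k},\ldots,Y_0)$ have the law of $(X_2,\ldots,X_m)$. For $t = 1,\ldots,k+1$ in turn, put $A_t = (Y_{t-k},\ldots,Y_{t-1})$, and draw $Y_t$ from $\nu_{A_t}$ conditionally on all previous points. By exchangeability and induction, each window $(Y_{t-k},\ldots,Y_t)$ has law $\mu$, and each $A_t$ has the law of $(X_2,\ldots,X_m)$.

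The tuples $A_t$ and $A_{t+1}$ have $m-2$ points in common. Comparing each of them with this common part by Lemma \ref{lem:one-step}, we get $(\E W_2^2(\nu_{A_t},\nu_{A_{t+1}}))^{1/2} \leq 2 \sqrt{2g}$. By the triangle inequality:
\begin{equation} \label{eq:drift}
\E W_2^2(\nu_{A_t},\nu_{A_1}) \leq R^2 \;\;\; \forall t = 1,\ldots,k+1 ~.
\end{equation}
We write $A = A_1$ for the old points and $Y = A_{k+1} = (Y_1,\ldots,Y_k)$ for the new ones. The chain rule gives:
\begin{equation} \label{eq:chain}
h(Y | A) = \sum_{t=1}^k h(Y_t | A_t) = kq ~.
\end{equation}

\subsubsection{Adding a Gaussian vector}

Let $\mathbf{G} = (G_1,\ldots,G_k)$ consist of independent standard Gaussian vectors in $\Real^n$, independent of everything else.

\begin{lem} \label{lem:continuity}
Under (\ref{eq:assume}), $h(Y + \sigma \mathbf{G} | A) \leq h(Y | A) + 9n$.
\end{lem}
\begin{proof}
Let $e^{-U}$ be the conditional density of $Y_1 + \sigma G_1$ given $A$. As for any convolution with a Gaussian of covariance $\sigma^2 Id$, we have $\nabla^2 U \leq \sigma^{-2} Id$. Hence for all $y,v \in \Real^n$:
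\begin{equation} \label{eq:Taylor}
U(y+v) \leq U(y) + \scalar{\nabla U(y),v} + \frac{|v|^2}{2\sigma^2} \leq U(y) + \frac{\sigma^2}{2} |\nabla U(y)|^2 + \frac{|v|^2}{\sigma^2} ~.
\end{equation}
By definition $\E U(Y_1 + \sigma G_1) = q + \Delta$. Conditionally on $A$, de Bruijn's identity says that the derivative in $s$ of the entropy of $Y_1 + \sqrt{s} G_1$ is half of its Fisher information, and the latter is non-increasing in $s$. Integrating over $s \in (0,\sigma^2)$ and averaging over $A$, we obtain:
\[
\frac{\sigma^2}{2} \E |\nabla U(Y_1 + \sigma G_1)|^2 \leq \Delta ~.
\]

Fix $t \leq k$. Conditionally on the points preceding $Y_t$, couple $Y_t$ optimally with a vector $Y'$ of law $\nu_A$, independently of $\mathbf{G}$. Then $(A,Y')$ has the law of $(A,Y_1)$, and $\E |Y_t - Y'|^2 \leq R^2$ by (\ref{eq:drift}). We bound entropy by cross-entropy, and apply (\ref{eq:Taylor}) with $y = Y' + \sigma G_t$ and $v = Y_t - Y'$:
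\[
h(Y_t + \sigma G_t | A) \leq \E U(Y_t + \sigma G_t) \leq q + 2 \Delta + \frac{R^2}{\sigma^2} ~.
\]
Now sum over $t$. By subadditivity of entropy, (\ref{eq:chain}), Lemma \ref{lem:add-G} and (\ref{eq:assume}):
\[
h(Y + \sigma \mathbf{G} | A) - h(Y | A) \leq 2k\Delta + \frac{k R^2}{\sigma^2} \leq 8n + \eps^2 n \leq 9n ~. \qedhere
\]
\end{proof}

\subsubsection{A lower bound on the entropy of the centroid}

Decompose $Y$ into its centroid and its shape:
\[
w := \frac{1}{k} \sum_{t=1}^k Y_t ~,~~ S := (Y_1 - w,\ldots,Y_k - w) ~.
\]
The shape takes values in the subspace of $k$-tuples with sum zero, and its entropy is computed there. Up to an additive constant from the linear change of variables:
\[
h(Y|A) = h(S|A) + h(w|S,A) ~.
\]
Both terms on the right are bounded above, by finiteness of second moments, so both are finite by (\ref{eq:chain}).

Let $\xi$ be the centroid of $\sigma \mathbf{G}$. It is Gaussian with covariance $\frac{\sigma^2}{k} Id$, and it is independent of the shape of $\sigma \mathbf{G}$. Adding an independent vector cannot decrease entropy, and so:
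\begin{align*}
h(Y + \sigma \mathbf{G} | A) - h(Y|A) &\geq h(Y + (\xi,\ldots,\xi) | A) - h(Y|A) \\
&= h(w + \xi | S,A) - h(w | S,A) \geq h(\xi) - h(w|S,A) ~.
\end{align*}
Together with Lemma \ref{lem:continuity}, this yields:
\begin{equation} \label{eq:lower}
h(w | S,A) \geq h(\xi) - 9n ~.
\end{equation}

\subsubsection{An upper bound on the entropy of the centroid}

We now use that the constraints are translation invariant: $Q(Y) = w + Q(S)$. Almost surely $Q(S)$ is a convex body, and:
\[
b(Y) = w + \frac{\int_{Q(S)} y \, e^{-|y+w|^2/2} dy}{\int_{Q(S)} e^{-|y+w|^2/2} dy} ~.
\]
For fixed $S$, the derivative of this expression in $w$ is $Id - \Cov(\nu_Y)$. Set:
\[
\delta := \eps \sigma ~,~~ F := b(Y) + \delta w ~.
\]
By (\ref{eq:BL}), the map $w \mapsto F$ has symmetric derivative $(1+\delta) Id - \Cov(\nu_Y) \geq \delta \, Id$. It is therefore a diffeomorphism of $\Real^n$, and:
\[
h(F | S,A) = h(w | S,A) + \E \log \det \brac{(1+\delta) Id - \Cov(\nu_Y)} ~.
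\]
For $\lambda \in [0,1]$ we have $\log(1 + \delta - \lambda) \geq \lambda \log \delta$, since the left-hand side is concave in $\lambda$ and the inequality holds at both endpoints. Also $1/\sigma \leq n^3$. Lemma \ref{lem:cov} thus gives:
\begin{equation} \label{eq:Jacobian}
h(w|S,A) - h(F|S,A) \leq \frac{n}{3 \log n} \log \frac{1}{\eps \sigma} \leq n + \frac{n}{2} \log \frac{1}{\eps} ~.
\end{equation}

On the other hand, $F$ is close to a function of $A$. Indeed, $\E |b(Y) - b(A)|^2 \leq R^2$ by (\ref{eq:drift}), and $\E |w|^2 \leq n/k$ by (\ref{eq:Harge}) applied to $\mu$. Using (\ref{eq:assume}):
\[
\brac{\E |F - b(A)|^2}^{1/2} \leq R + \delta \sqrt{n/k} \leq 2 \eps \sigma \sqrt{n/k} = 2 \eps \brac{\E |\xi|^2}^{1/2} ~.
\]
Among random vectors with a given second moment, the Gaussian with scalar covariance has the largest entropy. Hence:
\[
h(F|S,A) \leq h(F - b(A)) \leq h(\xi) + n \log (2\eps) ~.
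\]
Inserting this into (\ref{eq:Jacobian}), and recalling that $\eps = e^{-22}$:
\[
h(w|S,A) \leq h(\xi) + n \brac{1 + \log 2 - 11} < h(\xi) - 9n ~.
\]
This contradicts (\ref{eq:lower}), and Theorem \ref{thm:edge} is proved. \qed

\section{Thin-Shell Estimates} \label{sec:shell}

We keep the assumption $3 \leq m \leq n$. With $g_0$ as in Theorem \ref{thm:edge}, set:
\begin{equation} \label{eq:eta}
\eta := \frac{g_0}{6N} = \frac{c_1}{6 m^8 \log^4 n} ~,~~ \BB := [1,1+3\eta]^{\EE} ~.
\end{equation}

\begin{thm} \label{thm:shell}
For every $D \in \BB$, $e \in \EE$ and $u \in (0,1)$:
\[
\mu_D \brac{ \abs{d_e - D_e} \geq u } \leq \exp(-g_0 u / 6) ~.
\]
\end{thm}

\begin{proof}
For $s > -D_e$, let $\varphi(s)$ be the value of $V$ after replacing $D_e$ by $D_e + s$. The set $\set{(x,D) ; x \in \CC(D)}$ is convex, so $\varphi$ is concave by Pr\'ekopa's theorem on marginals of log-concave functions. Since $d_e \leq D_e$ on $\CC(D)$, the probability in question equals $\exp(\varphi(-u) - \varphi(0))$.

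We have $\CC(D) \subset (1+3\eta) \CC(\mathbf{1})$, so the log-Lipschitz estimate (\ref{eq:dilation}) gives:
\[
\varphi(0) \leq V(\mathbf{1}) + 3 \eta N = V(\mathbf{1}) + g_0/2 ~.
\]
Next, suppose that $d_f(x) \leq 1$ for all $f \neq e$. Then $d_e(x) \leq 2 \leq D_e + 3$, by the triangle inequality through a third point. Such an $x$ therefore satisfies all of the constraints defining $\varphi(3)$, and Theorem \ref{thm:edge} gives:
\[
\varphi(3) \geq V(\mathbf{1}) + g_0 ~.
\]
By concavity:
\[
\frac{\varphi(0) - \varphi(-u)}{u} \geq \frac{\varphi(3) - \varphi(0)}{3} \geq \frac{g_0}{6} ~. \qedhere
\]
\end{proof}

\section{Exact Distances} \label{sec:exact}

Theorem \ref{thm:shell} concerns one value of $D$ at a time. The following proposition, proved in the Appendix, lets us treat all values together.

\begin{prop} \label{prop:sampler}
Let $3 \leq m \leq n$. There is a random map $\Phi : \BB \rightarrow \Real^N$ such that:
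\begin{enumerate}
\item For each $D \in \BB$, $\Phi(D)$ has the law of $X + n^{-4} \Gamma$, where $X \sim \mu_D$ and $\Gamma \sim \gamma_N$ are independent.
\item With probability at least $3/4$:
\[
|\Phi(D) - \Phi(D')| \leq n^{22} \norm{D - D'}_\infty^{1/2} \;\;\; \forall D,D' \in \BB ~.
\]
\end{enumerate}
\end{prop}

\begin{thm} \label{thm:section}
If $m \geq 3$ and $m^{17} \leq c n / \log^9 n$, then there is a continuous map $\Phi : \BB \rightarrow \Real^N$ with:
\[
\abs{d_e(\Phi(D)) - D_e} \leq \eta \;\;\; \forall D \in \BB \;\;\; \forall e \in \EE ~.
\]
\end{thm}

\begin{proof}
If $c$ is small enough, the assumption on $m$ ensures that:
\begin{equation} \label{eq:choice}
\eta \geq \frac{1}{n} ~,~~ 2N \geq \frac{\eta g_0}{18} = \frac{c_1^2 n}{108 \, m^{15} \log^8 n} \geq 30 m^2 \log n ~.
\end{equation}
For a Euclidean unit vector $v$, Jensen's inequality gives $T \geq \E \norm{\scalar{G,v} v} = \sqrt{2/\pi} \norm{v}$. Consequently:
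\begin{equation} \label{eq:Lip}
\abs{d_e(x) - d_e(y)} \leq \sqrt{\pi} \, T |x-y| \leq n |x-y| \;\;\; \forall x,y \in \Real^N ~.
\end{equation}

Let $\Phi$ be the random map of Proposition \ref{prop:sampler}, and fix $D \in \BB$. By Gaussian concentration, $|\Gamma| \leq 3\sqrt{N} \leq 3n$ outside an event of probability $e^{-2N}$. In that case, by (\ref{eq:Lip}), adding $n^{-4} \Gamma$ changes each distance by at most $3n^{-2} \leq \eta/3$. Theorem \ref{thm:shell} with $u = \eta/3$ and (\ref{eq:choice}) now give:
\[
\P \brac{ \max_{e \in \EE} \abs{d_e(\Phi(D)) - D_e} > \frac{2\eta}{3} } \leq \binom{m}{2} e^{-\eta g_0/18} + e^{-2N} \leq m^2 n^{-30 m^2} ~.
\]

The box $\BB$ has an $n^{-50}$-net, in the metric $\norm{\cdot}_\infty$, of cardinality at most $n^{50 |\EE|} \leq n^{25 m^2}$. Since $m^2 n^{-5m^2} < 1/2$, some realization of $\Phi$ has error at most $2\eta/3$ at every point of the net, and also satisfies the H\"older estimate of Proposition \ref{prop:sampler}. This realization is continuous. Passing from a point of $\BB$ to a nearest point of the net changes $d_e(\Phi(D)) - D_e$ by at most
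\[
n \cdot n^{22} \cdot n^{-25} + n^{-50} \leq \eta/3 ~,
\]
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
By (\ref{eq:eta}), if $c$ is small enough then the given numbers $d_{ij}$ lie in $[1,1+\eta/2]$. For $e = \set{i,j}$, set $\ell_e := (1+\eta) d_{ij}$, so that $\ell_e \in [1+\eta,1+2\eta]$. With $\Phi$ as in Theorem \ref{thm:section}, define:
\[
\Psi(D)_e := \ell_e + D_e - d_e(\Phi(D)) ~,~~ D \in \BB ~.
\]
The map $\Psi$ is continuous, and $\abs{\Psi(D)_e - \ell_e} \leq \eta$, so it sends $\BB$ into itself. By Brouwer's theorem it has a fixed point $D$, at which $d_e(\Phi(D)) = \ell_e$ for every $e$. The configuration $x = \Phi(D) / (1+\eta)$ has the required distances.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m = \lfloor (c n / \log^9 n)^{1/17} \rfloor$, with $c$ the constant of Theorem \ref{thm:embed}. If $m \geq 3$, apply that theorem with all $d_{ij} = 1$. Otherwise the trivial bound $e(K) \geq 2$ suffices.
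\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{thm}{0}
\setcounter{equation}{0}

Here we prove Proposition \ref{prop:sampler}. For $D \in \BB$, $t \geq 0$ and $\theta \in \Real^N$, let $\mu_{D,t,\theta}$ be the probability measure on $\CC(D)$ with density proportional to:
\[
p(x) := \exp \brac{ \scalar{\theta,x} - (1+t) |x|^2/2 } ~,
\]
and let $a_D(t,\theta)$ be its barycenter.

\begin{lem} \label{lem:drift}
We have $a_D(t,0) = 0$, and $\theta \mapsto a_D(t,\theta)$ is Lipschitz with constant $1/(1+t)$. Moreover, for all $D,D' \in \BB$:
\[
|a_D(t,\theta) - a_{D'}(t,\theta)| \leq 3 \norm{D-D'}_\infty^{1/2} (\sqrt{N} + |\theta|) ~.
\]
\end{lem}
\begin{proof}
The first claim holds because $\CC(D)$ is symmetric. The derivative of $a_D$ in $\theta$ is $\Cov(\mu_{D,t,\theta})$, so the second follows from (\ref{eq:BL}).

For the third, put $u = \norm{D-D'}_\infty$, and let $D''$ be the coordinatewise maximum of $D$ and $D'$. All coordinates of $D$ are at least $1$, so $\CC(D) \subset \CC(D'') \subset (1+u) \CC(D)$. For every $x$:
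\[
\frac{p((1+u)x)}{p(x)} \leq \exp \brac{u (\scalar{\theta,x} - |x|^2)} \leq \exp(u |\theta|^2/4) ~.
\]
A change of variables therefore gives:
\[
H(\mu_{D,t,\theta} | \mu_{D'',t,\theta}) = \log \frac{\int_{\CC(D'')} p}{\int_{\CC(D)} p} \leq u \brac{N + |\theta|^2/4} ~.
\]
By (\ref{eq:T2}), $|a_D(t,\theta) - a_{D''}(t,\theta)| \leq \sqrt{2u} (\sqrt{N} + |\theta|)$. The same bound holds with $D'$ in place of $D$, and we add the two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sampler}]
Let $(B_t)$ be a standard Brownian motion in $\Real^N$. The drift $a_D$ is continuous, and uniformly Lipschitz in $\theta$. Hence for every continuous path $B$ and every $D \in \BB$, the equation:
\begin{equation} \label{eq:SL}
\theta^D_t = \int_0^t a_D(s,\theta^D_s) \, ds + B_t
\end{equation}
has a unique solution. Set $\tau = n^8$ and $\Phi(D) := \theta^D_\tau / \tau$.

Equation (\ref{eq:SL}) is the stochastic localization equation for $\mu_D$. Its solution has the law of the process $Z_t = tX + B'_t$, where $X \sim \mu_D$ and $B'$ is an independent Brownian motion (see \cite{ElAlaouiMontanari}). Indeed, by Bayes' formula the conditional mean of $X$ given $(Z_s)_{s \leq t}$ is $a_D(t,Z_t)$. Thus $Z_t - \int_0^t a_D(s,Z_s) ds$ is a Brownian motion by L\'evy's characterization, and uniqueness for (\ref{eq:SL}) identifies the two laws. Taking $t = \tau$ proves the first assertion.

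Let $M = \sup_{t \leq \tau} |B_t|$. Doob's inequality gives $\E M^2 \leq 4N\tau \leq 4 n^{10}$, so $M \leq 4n^5$ with probability at least $3/4$. We work on this event. By Lemma \ref{lem:drift}:
\[
|\theta^D_t| \leq M + \int_0^t \frac{|\theta^D_s|}{1+s} ds \;\;\; \forall t \leq \tau ~,
\]
and Gronwall's lemma yields $|\theta^D_t| \leq (1+\tau) M \leq 8 n^{13}$ for all $D \in \BB$ and $t \leq \tau$. Applying Lemma \ref{lem:drift} again, with $u = \norm{D-D'}_\infty$:
\[
|\theta^D_t - \theta^{D'}_t| \leq 3 \tau \sqrt{u} \, (n + 8n^{13}) + \int_0^t \frac{|\theta^D_s - \theta^{D'}_s|}{1+s} ds \;\;\; \forall t \leq \tau ~.
\]
A second use of Gronwall's lemma, followed by division by $\tau$, gives:
\[
|\Phi(D) - \Phi(D')| \leq 3 (1+\tau) (n + 8n^{13}) \sqrt{u} \leq 54 \, n^{21} \sqrt{u} \leq n^{22} \sqrt{u} ~. \qedhere
\]
\end{proof}

\end{document}
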